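\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}

\title{Drift Orbits Along the Lyapunov Family in the Elliptic Restricted Three Body Problem, for All Mass Ratios Outside a Discrete Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Planar Elliptic Restricted Three Body Problem has orbits which diffuse along the Lyapunov family of $L_1$, for all mass ratios outside a discrete subset of $(0,1)$. For every small eccentricity these orbits visit any prescribed infinite sequence of energies from a fixed interval, and each transfer takes polynomial time. Earlier proofs for this family validated a Melnikov condition by computer, for one mass ratio at a time. Here homoclinic orbits come from an action estimate, and the Melnikov functions are shown to be nonzero by a $5$-adic study of resonances at $L_1$.
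\end{abstract}

\section{Introduction}

The Planar Circular Restricted Three Body Problem (PCR3BP) conserves its Hamiltonian, which we call the energy. If the primaries move on ellipses of eccentricity $\eps$ we obtain the elliptic problem (PER3BP), where this is no longer so. Following Arnold \cite{Arn}, one asks for orbits whose energy changes by an amount independent of $\eps$. We study this question along the Lyapunov orbits of the libration point $L_1$.

The usual argument needs two facts. The stable and unstable manifolds of these orbits must intersect transversally, and a Melnikov function must be nonzero. In \cite{CZ,CGL} this scheme was carried out with numerical input. Capi\'nski and Wodka \cite{CW} validated both facts in interval arithmetic, using the mechanism of \cite{CGMM}. They treat the Jupiter--Sun mass ratio and a segment of the family of length $10^{-9}$. They shadow any finite sequence of energies, for $\eps$ below a threshold that may depend on the sequence. Capi\'nski and Gidea \cite{CG} treat the Neptune--Triton system, also by computer. They obtain an explicit range of $\eps$, diffusion times and symbolic dynamics, and in \cite{CG2} they pass to the full three body problem. Each of these proofs concerns one choice of the masses.

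Other regions of the phase space have been studied as well. For nearly parabolic motions far from the primaries, diffusion is proved analytically in \cite{DKRS} for small mass ratios, and in \cite{GPS} for all unequal masses. Mean motion resonances are treated in \cite{GKMR}.

Near $L_1$ even the existence of homoclinic orbits seems to have been known only in special ranges. These are small mass ratios \cite{McG,LMS,LS2} and mass ratios close to $1/2$ \cite{LS1}. The results of \cite{LS1,LS2} leave open whether the two manifolds coincide.

We prove diffusion along the Lyapunov family for all mass ratios outside a discrete set. The proof has two new ingredients. The first is an elementary argument which gives homoclinic orbits for every mass ratio, at all energies slightly above that of $L_1$. It combines McGehee's area argument \cite{McG} and Conley's spirals \cite{Con} with the contact estimate of \cite{AFKP} and Hopf's secant map \cite{Hopf}. The second replaces the computation of a Melnikov sum. If the Melnikov functions of all orders vanished, the homoclinic excursion would preserve the poles of a formal first integral. That resonances create such poles is Poincar\'e's idea \cite{Poi}. The difficulty is to prove that their residues are nonzero, and we do so by reduction modulo $5$.

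The diffusion mechanism is a version of the scattering map method \cite{DLS,GLS,GT}. Analyticity in the mass ratio is used in the spirit of Xia \cite{Xia}. The main theorem relies on one published computer assisted fact, for a single tiny interval of mass ratios (Theorem \ref{th:anchor}).

Section \ref{sec:prel} collects the preliminaries and section \ref{sec:mech} gives the diffusion mechanism. The results are stated in section \ref{sec:main} and proved in section \ref{sec:proof}. Three computations are placed in the appendices.

\section{Preliminaries}\label{sec:prel}

\subsection{Notations}

We combine the eccentricity and the true anomaly $\theta$ into
\[ s=\tfrac12\eps e^{i\theta}. \]
For smooth functions of $s$ and of other variables $y$ we write $g\equiv_j g'$ if the Taylor polynomial of $g-g'$ of degree $j$ in $(s,\bar s)$ is divisible by $\bar s$. This relation is preserved under composition with maps $(y,s)\mapsto(y',se^{it})$, where $y'$ and $t$ are smooth in $(y,s)$. We write $[x^k]g$ for a Taylor coefficient.

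\subsection{The Planar Elliptic Restricted Three Body Problem}

Let $\mu\in(0,1)$ and $z=(X,Y,P_X,P_Y)$. In pulsating coordinates the Hamiltonian is
\[
H_\eps=\frac{(P_X+Y)^2+(P_Y-X)^2}{2}-\frac{\Omega}{1+s+\bar s},\qquad
\Omega=\frac{X^2+Y^2}{2}+\frac{\mu}{r_1}+\frac{1-\mu}{r_2},
\]
where $r_1,r_2$ are the distances to $(\mu-1,0)$ and $(\mu,0)$. With $ds/d\theta=is$ the system is autonomous in $(z,s)$. It has the reversing symmetry
\[ \cR(X,Y,P_X,P_Y,s)=(X,-Y,-P_X,P_Y,\bar s). \]

Let $h_*(\mu)=H_0(L_1)$. For $h$ slightly above $h_*$, the bounded component of $\{H_0=h\}$ consists of two lobes, one around each primary, joined by a neck \cite{Con}. We work in the lobe of the mass $1-\mu$. The other lobe is obtained by replacing $\mu$ with $1-\mu$.

We regularise collisions with this primary by the Levi-Civita change
\[ q:=X-\mu+iY=v^2,\qquad p:=P_X+i(P_Y-\mu)=u/(2\bar v), \]
with $(v,u)\sim(-v,-u)$. The Hamiltonian $|v|^2(H_\eps-E)$, where $-E$ is conjugate to $\theta$, is analytic, and $u\neq0$ at a collision. All Poincar\'e maps below are taken for the regularised flow. They are analytic in $(z,s,\bar s,\mu)$ and multiply $s$ by $e^{it}$, where $t$ is the elapsed anomaly. We denote the vector field of the PCR3BP by $\cV$, with the regularised time understood away from $L_1$.

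Let $d_1,d_2$ be the values of $r_1,r_2$ at $L_1$, so $d_1+d_2=1$, and put $d=d_1d_2$. The equilibrium condition reads
\begin{equation}\label{eq:masses}
\frac{\mu}{d_1^3}=\frac{1+d_2+d_2^2}{1-2d-d^2},\qquad
\frac{1-\mu}{d_2^3}=\frac{1+d_1+d_1^2}{1-2d-d^2}.
\end{equation}
Let $c=(4-2d)/(1-2d-d^2)\in(4,8]$ be the sum of these two numbers. In coordinates $x,y$ centred at $L_1$ the linearised equations are
\begin{equation}\label{eq:lin}
x''-2y'=(1+2c)x,\qquad y''+2x'=(1-c)y .
\end{equation}
Their exponents $\pm\lambda,\pm i\omega$ satisfy
\begin{equation}\label{eq:char}
2c^2-(\omega^2+1)c-(\omega^2-1)^2=0,\qquad \lambda^2=\omega^2+c-2 .
\end{equation}
It follows that $2<\omega<3$, and that $d\omega/d\mu\ne0$ except at $\mu=1/2$, where $\omega$ has its maximum.

\subsection{Three results on the circular problem}

\begin{theorem}[\cite{Mos,Gio}]\label{th:moser}
For $\mu$ in a compact subinterval of $(0,1)$ there are real analytic symplectic coordinates $(\xi,\eta,w)\in\mathbb R^2\times\mathbb C$ near $L_1$ in which
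\[ H_0=h_*+N(a,I,\mu),\qquad a=\xi\eta,\quad I=|w|^2/2,\quad N=-\lambda a+\omega I+\cdots . \]
They depend analytically on $\mu$, and $\cR(\xi,\eta,w)=(\eta,\xi,\bar w)$.
\end{theorem}

The last sentence follows from the construction by Lie series. Generating functions without resonant terms respect $\cR$, and the bound on the divisors holds uniformly for complex $\mu$ near the interval.

From now on $\lambda=-N_a$ and $\omega=N_I$ are functions of $(a,I,\mu)$. The flow is $\xi'=\lambda\xi$, $\eta'=-\lambda\eta$, $w'=i\omega w$. We put $\varphi=\arg w$, and choose signs so that the positive $\xi$ and $\eta$ axes lie in our lobe. The Lyapunov orbit $\gamma_h$ is the circle $\xi=\eta=0$, $|w|=r$ on the level $h$. Its period is $T=2\pi/\omega$.

The form $\alpha=-q\cdot dp=\frac12(u\cdot dv-v\cdot du)$ is a smooth primitive of the symplectic form.

\begin{lemma}[\cite{AFKP}]\label{lem:contact}
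On the regularised lobe of the level $h_*$ we have $\alpha(\cV)>0$ except at $L_1$.
\end{lemma}
\begin{proof}
Put $\varrho=|q|$. By \cite[Section 5]{AFKP}, the lobe lies over the disc $\varrho\le d_2$. On this disc $\Omega_{\varrho\varrho}\ge1$, and $\Omega_\varrho<0$ except at $L_1$. On its boundary $\Omega\le\Omega(L_1)$. So $\Omega_\varrho^2-2(\Omega-\Omega(L_1))$ is nonincreasing along rays, and is positive at their ends. The only exception is the ray through $L_1$, along which it decreases strictly to zero. Hence
\[ q\cdot\partial_qH_0\ge\varrho\Big(|\Omega_\varrho|-\sqrt{2(\Omega-\Omega(L_1))}\Big)>0 . \]
At a collision the regularised value of $\alpha(\cV)$ is $1-\mu$.
\end{proof}

Capi\'nski and Wasieczko-Zaj\k ac obtain a homoclinic orbit to $L_1$ by validating the following statement in interval arithmetic.

\begin{theorem}[\cite{CWZ}]\label{th:anchor}
For $\mu\in0.004253863522+10^{-10}[-1,1]$, a branch of the unstable manifold of $L_1$ crosses $\{Y=0\}$ transversally at a point $z(\mu)$ which depends continuously on $\mu$. The coordinate $P_X$ of $z(\mu)$ has opposite signs at the two ends of this interval.
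\end{theorem}

\section{Diffusion mechanism}\label{sec:mech}

In this section $\mu$ is fixed and $J$ is a compact interval of energies with nonempty interior. For $h$ near $J$ we are given a smooth family of collision-free hyperbolic periodic orbits $\gamma_h$, of period $T(h)$. Each of them crosses $\{Y=0\}$ transversally at a fixed point of $\cR$.

\begin{definition}
We call $J$ a \emph{drift interval of order $j$} if there are $\eps_0,\mathcal M>0$ with the following property. For every $\eps\in(0,\eps_0]$ and every infinite sequence $h_1,h_2,\ldots\in J$, the PER3BP has a collision-free solution $z(\theta)$, $\theta\ge\theta_1$, and there are times $\theta_i\nearrow\infty$, such that
\[
\operatorname{dist}\big(z(\theta_i),\gamma_{h_i}\big)\le\mathcal M\eps,\qquad
\theta_{i+1}-\theta_i\le\mathcal M\eps^{-j}|\log\eps| .
\]
\end{definition}

In particular $H_0(z(\theta_i))=h_i+O(\eps)$.

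\subsection{The normally hyperbolic manifold and the scattering map}

Let $f$ be the return map to $\{Y=0\}$ near the symmetric points of the $\gamma_h$, in the variables $(z,s)$. As in \cite{CW}, we multiply $\eps$ by a cut-off function of $H_0$ which equals one near $J$. This keeps the symmetry $\cR$ and does not affect the orbits constructed below.

For small $|s|$, normal hyperbolicity \cite{HPS} gives an invariant manifold $\Lambda=\cR\Lambda$ with coordinates $(h,s)$, where $h=H_0$. It also gives coordinates $(y,x_u,x_s)$, $y\in\Lambda$, in which the local manifolds are $W^u=\{x_s=0\}$ and $W^s=\{x_u=0\}$, and their fibres are $y=\mathrm{const}$. These objects have as many derivatives as we need, also at $s=0$.

A transverse homoclinic orbit to $\gamma_{h_0}$ defines a Poincar\'e map $G$ from a neighbourhood of a point of $W^u$ to a neighbourhood of a point of $W^s$. The channel $\Gamma=W^u\cap G^{-1}(W^s)$ is parameterised by $(h,s)$. The scattering map \cite{DLS} is $\sigma:y(x)\mapsto y(Gx)$, $x\in\Gamma$.

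A \emph{horizontal curve} is a graph of small slope over the whole range of $x_u$. It is \emph{$\delta$-close to $y_0$} if $|y-y_0|+|x_s|\le\delta$ on it.

\begin{lemma}\label{lem:curves}
There is $\kappa<1$ such that the following holds for small $\delta$ and large $k$. Let a horizontal curve be $\delta$-close to a point $y_0$ from a compact part of the domain of $\sigma$. Then there is $y^+=\sigma(y_0)+O(\delta)$, independent of $k$, such that $f^k\circ G$ maps a subarc onto a horizontal curve which is $\kappa^k$-close to $f^k(y^+)$. After $G$ and $\lfloor k/2\rfloor$ iterates the subarc is within $\kappa^k$ of $f^{\lfloor k/2\rfloor}(y^+)$.
\end{lemma}
\begin{proof}
The image under $G$ crosses $W^s$ uniformly transversally, on the fibre of some $y^+=\sigma(y_0)+O(\delta)$. The inclination lemma (see e.g. \cite{GT}) gives a subarc which stays in the chart for $k$ iterates and ends as a horizontal curve. At step $i$ it satisfies $x_u=O(\kappa_0^{k-i})$ and $x_s=O(\kappa_0^i)$, with $\kappa_0<1$. So it starts within $O(\kappa_0^k)$ of the crossing point, and at each step $y\circ f-f\circ y=O(x_ux_s)=O(\kappa_0^k)$. In a suitable norm the Lipschitz constant of $f|_\Lambda$ is as close to one as we wish, and the claim follows.
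\end{proof}

\subsection{A criterion of arbitrary order}

We call $h_0$ \emph{$j$-nonresonant} if $kT(h_0)\notin2\pi\mathbb Z$ for $1\le k\le7j$.

\begin{lemma}
If $h_0$ is $j$-nonresonant, then near $h=h_0$ there is a real function $\cE=h+O(|s|)$ on $\Lambda$ with $\cE\circ\cR=\cE$ and $\cE\circ f-\cE=O(|s|^{j+1})$.
\end{lemma}
\begin{proof}
Start with $\cE=h$, and suppose that the error is $O(|s|^k)$ with $k\le j$. A term $e(h)s^l\bar s^{k-l}$ of the error with $2l\ne k$ is removed by adding the same term, divided by $1-e^{i(2l-k)T}$, to $\cE$. The error becomes $e_0(h)|s|^k+O(|s|^{k+1})$. Since $\cR f\cR=f^{-1}$, the error of $\cE\circ\cR$ has the opposite leading term. So $(\cE+\cE\circ\cR)/2$ has error $O(|s|^{k+1})$.
\end{proof}

We extend $\cE$ to $W^u\cup W^s$ as a constant on fibres, and put $\Delta=\cE\circ G-\cE$ on $\Gamma$. This is the change of $\cE$ under $\sigma$.

\begin{definition}
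The energy $h_0$ is \emph{$j$-regular} if it is $j$-nonresonant and, for some transverse homoclinic orbit,
\[ \Delta\equiv_j s^j\Psi(h)\qquad\text{with }\Psi(h_0)\ne0 . \]
\end{definition}

Our verifications of this condition will not depend on the choice of the cut-off or of $\cE$. The condition says nothing about the lower harmonics of $\Delta$, which may be much larger than $\eps^j$.

\begin{theorem}\label{th:criterion}
If every $h_0\in J$ is $j$-regular for some $j=j(h_0)$, then $J$ is a drift interval. Its order is at most the supremum of these $j$.
\end{theorem}
\begin{proof}
We first work near one $h_0$, on $|s|=\eps/2$. Use $(E,s)$, with $E=\cE$, as coordinates on $\Gamma$. Then
\[ \Delta=P_{E,\eps}(\theta)+O(\eps^{j+1}), \]
where $P$ is a real trigonometric polynomial of degree $j$. Only the monomial $s^j$ contributes to its $j$-th coefficient, so $\|P\|_\infty\ge c_0\eps^j$ with $c_0>0$. By Bernstein's inequality there is an arc of length $1/j$ on which $P$ has constant sign and $|P|\ge\|P\|_\infty/2$.

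The mirror image of the homoclinic orbit gives a second channel, with a function $\Delta'$. At $x'=\cR Gx$ we have $\Delta'(x')=-\Delta(x)$ and $\cE(x')=E+\Delta(x)$. Since $\partial_E\Delta'=O(\eps)$, moving $x'$ back to the level $E$ changes $\Delta'$ by $O(\eps\|P\|_\infty)$. The variables $s$ at $x$, at $x'$ and at their base points are smooth functions of $(E,s)$ with equal moduli. So their arguments are related by isometries of the circle, up to $O(\eps)$.

Hence each circle $\{\cE=E,\ |s|=\eps/2\}\subset\Lambda$ contains two arcs of length $0.95/j$ with the following property. On the first, one of the two scattering maps increases $\cE$ by at least $c_0\eps^j/3$. On the second, the other map decreases $\cE$ by at least that much. All changes are $O(\eps)$.

The map $f|_\Lambda$ changes $\cE$ by $O(\eps^{j+1})$ and rotates $\theta$ by approximately $T(h_0)$. The multiples of $T(h_0)$ meet every arc of length $0.9/j>2\pi/(7j)$. So, on a small neighbourhood of $h_0$, there is $K$ such that any $K$ consecutive iterates pass through both arcs.

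Cover $J$ by finitely many such neighbourhoods, and let $\bar j$ be the largest of their orders. Take $k_1=O(|\log\eps|)$ with $\kappa^{k_1}\le\eps^{\bar j+1}$. Suppose that a horizontal curve is $\eps^{\bar j+1}$-close to a point of one of the arcs. We apply Lemma \ref{lem:curves} with the corresponding channel. We choose $k\in[k_1,k_1+K]$ so that $f^k(y^+)$ lies in whichever arc we want to use next, and repeat.

Each stage takes time $O(|\log\eps|)$. It changes $\cE$ in the chosen direction by at least $c_0\eps^j/4$ and by at most $O(\eps)$. Crossing the neighbourhoods one after another, we come within $O(\eps)$ of any target $h_i$ in $O(\eps^{-\bar j})$ stages. In the middle of the next passage the orbit is $O(\eps)$-close to $\gamma_{h_i}$. We make at least one stage for each target. The subarcs of the initial curve are nested and compact, so they have a common point.

It remains to avoid collisions. The collision set has codimension two and the flow is nowhere tangent to it. So the initial conditions which lead to a collision lie on countably many hypersurfaces. By Sard's theorem we can take the initial curve transverse to all of them, and then it contains only countably many such points. At each stage we could also take $k\in[2k_1,2k_1+K]$, which gives a disjoint subarc. We thus have uncountably many admissible points, and one of them is collision-free.
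\end{proof}

\begin{lemma}\label{lem:F}
Let $h_0$ be $j$-nonresonant. Let $F$ be a smooth complex function near $W^u\cup W^s$, with $F=H_0$ at $s=0$ and $F\circ f\equiv_jF$. Then $\Delta\equiv_jF\circ G-F$ on $\Gamma$.
\end{lemma}
\begin{proof}
On $W^u$ the function $D=\cE-F$ vanishes at $s=0$, and $D\circ f\equiv_jD$. Let $D_k$ be its coefficient of $s^k$, $k\le j$, and suppose that $D_0,\dots,D_{k-1}$ vanish. Then $e^{ikt}D_k\circ f=D_k$ at $s=0$. Since $e^{ikT}\ne1$, $D_k$ vanishes at the fixed points. Since $|D_k|$ is constant along orbits, it vanishes on $W^u$. So $\cE\equiv_jF$ on $W^u$, and the same holds on $W^s$.
\end{proof}

\section{Statement of the main result}\label{sec:main}

From now on $\gamma_h$ are the Lyapunov orbits of $L_1$.

\begin{theorem}[Main theorem]\label{th:main}
For every $\mu_0\in(0,1/2)$ there is $\delta>0$ such that the set
\[ \cD=\{(\mu,h):\ \mu_0<\mu<1-\mu_0,\ \ 0<h-h_*(\mu)<\delta\} \]
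has a relatively closed subset $\cZ$ with the following properties. Near each point of $\cD$, the set $\cZ$ is contained in the zero set of a real analytic function which is not identically zero. Every compact interval $J$ with nonempty interior and $\{\mu\}\times J\subset\cD\setminus\cZ$ is a drift interval for the mass ratio $\mu$. In particular:
\begin{enumerate}
\item[(a)] The mass ratios for which the Lyapunov family has no drift interval have no accumulation point in $(0,1)$.
\item[(b)] For all but countably many $\mu\in(\mu_0,1-\mu_0)$ there is a closed discrete subset of $(h_*,h_*+\delta)$ such that every such interval in its complement is a drift interval.
\end{enumerate}
\end{theorem}

The energies in \cite{CW} need not lie in $\cD$. For them our mechanism, applied to the bounds validated there, gives the following.

\begin{theorem}\label{th:jupiter}
For the Jupiter--Sun mass ratio of \cite{CW}, the energies of the Lyapunov orbits which cross $\{Y=0\}$ at $X\in[-0.95,-0.95+10^{-9}]$ form a drift interval of order $1$.
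\end{theorem}

Compared with the main theorem of \cite{CW}, the sequence may be infinite, $\eps_0$ does not depend on it, and each transfer takes time $O(\eps^{-1}|\log\eps|)$.

One would like to know that $\cZ$ is empty, so that every mass ratio and every small interval is covered. We have not proved this. Also $\delta$, $\eps_0$ and the order $j$ in Theorem \ref{th:main} are not explicit, so for the particular system of \cite{CG} the estimates of that paper are stronger.

\section{Proof of the main result}\label{sec:proof}

We may assume that $\mu_0<0.004$. The proof has five steps, one in each of the following subsections.
\begin{enumerate}
\item We show that orbits which connect the two ends of the neck can be continued.
\item We deduce that transverse homoclinic orbits exist, outside a proper analytic subset of $\cD$.
\item We show that a formal first integral has poles at a dense set of resonances.
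\item We deduce that some Melnikov function is nonzero, and that this gives regular energies.
\item We apply Theorem \ref{th:criterion}.
\end{enumerate}

\subsection{Continuation of trips}

We fix a small $\rho$, and then $\delta\ll\rho^2$. On the level $h$ let $B=\{|\xi|,|\eta|\le\rho\}$ be the neck. Its faces $\Sigma^u=\{\xi=\rho\}$ and $\Sigma^s=\{\eta=\rho\}$ are discs with the coordinate $w$. Together they form a sphere. It bounds the compact part $M$ of the regularised level which lies on the side of our primary.

On both faces $I$ is an increasing function of $a$. Let $D^{u},D^{s}$ be the open discs $|w|<r$, where $a<0$, and let $C^{u},C^{s}$ be their boundaries. These circles lie on the unstable and the stable manifold of $\gamma_h$.

Orbits enter $M$ through $\Sigma^u$ and leave it through $\Sigma^s$. Points of $D^s$ go on to the other lobe, and points of $D^u$ come from it. A point of $\Sigma^s$ with $a>0$ makes a \emph{passage} through $B^+=\{0<\xi,\eta\le\rho\}$ and returns to $\Sigma^u$ by the map
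\begin{equation}\label{eq:passage}
(a,\varphi)\mapsto(a,\varphi+\Theta(a)),\qquad\Theta(a)=\frac\omega\lambda\log\frac{\rho^2}{a},
\end{equation}
in time $\Theta(a)/\omega$.

A \emph{trip} is an orbit segment in $M\cup B^+$ from $\Sigma^u$ to $\Sigma^s$. It is \emph{homoclinic} if it goes from $C^u$ to $C^s$. A trip defines a local Poincar\'e map $G$, which preserves $dI\wedge d\varphi$. A point starts at most one trip which ends in $\bar D^s$, and ends at most one trip which starts in $\bar D^u$. For a trip, let $\ell$ be the time spent in $M$, let $\Theta$ be the sum of $\Theta(a)$ over its passages, and let $A$ be the integral of $\alpha$ along it.

By a \emph{family} we mean a continuous family of trips indexed by $t\in[0,1)$ and ending in $\bar D^s$. We require that its initial points $x(t)$ run, injectively and at constant speed, along a segment in $\bar D^u$ or along an arc of $C^u$. The end points then form a regular injective analytic arc $g(t)$. Let $\psi(t)$ be a continuous argument of $g'(t)$. Below, $C_0$ denotes constants that may depend on the family.

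\begin{lemma}\label{lem:est}
There are $c_1,C>0$, independent of $(\mu,h)\in\cD$ and unchanged when $\delta$ is decreased, such that in every family
\[ A\ge c_1\ell+\tfrac12r^2\Theta,\qquad|\psi-\Theta|\le C\ell+C_0 . \]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:contact} and compactness, $\alpha(\cV)\ge2c_1>0$ on $M$ if $\delta$ is small. Each visit to $M$ begins by following the unstable branch of $L_1$ to the edge of the chart. So its duration is bounded below, and its action is at least some $c_2>0$ which does not depend on $\rho$.

In the chart, $\alpha$ differs from $I\,d\varphi-\eta\,d\xi$ by the differential of a smooth function. Hence the action of a passage is
\[ I\Theta(a)-a\log(\rho^2/a)+O(\rho)\ge\tfrac12r^2\Theta(a)-O(\rho). \]
We take $\rho$ so small that the last term is below $c_2/2$, and charge it to the preceding visit. This gives the first inequality.

Consider the plane bundle formed by the tangent spaces of the level modulo $\cV$. It is trivialised over $M$ by the quaternionic frame of the Levi-Civita coordinates, continuously in the parameters up to $h=h_*$. Since $\partial M$ is a sphere, we may prescribe the frame there. We take the frame of the coordinate $w$ on each face. Near the common edge we interpolate between the two, keeping the angle of $\partial_\varphi$ equal to $\varphi+\pi/2$. We extend the frame to $B^+$ with the same property.

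In $B^+$ the linearised flow preserves $\partial_\varphi$. So a passage rotates this direction by $\Theta(a)$, and any other direction by $\Theta(a)$ with an error of at most $\pi$. In $M$ directions rotate with bounded speed. There are $O(\ell)$ passages, and the argument of $x'(t)$ is bounded. This gives the second inequality.
\end{proof}

We decrease $\delta$ so that $Cr^2\le c_1$ on $\cD$. The next lemma says that, because the neck is thin, a trip cannot disappear by becoming infinitely long in $M$.

\begin{lemma}\label{lem:cont}
For every family, the limit point $x(1)$ starts a trip which ends in $\bar D^s$.
\end{lemma}
\begin{proof}
The form $d\alpha$ vanishes on the surface swept by the family. On both faces $\alpha-I\,d\varphi$ is exact. Stokes' theorem and Lemma \ref{lem:est} give
\begin{equation}\label{eq:A}
A(t)\le C_0+\int_{g|[0,t]}I\,d\varphi,\qquad A\ge c_1\ell,\qquad A\ge\tfrac12c_1\ell+\tfrac12r^2\psi-C_0 .
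\end{equation}
Let $\chi(t)$ be the continuous argument of $g(t)-g(0)$ with $\chi(0)=\psi(0)$. Suppose that $\chi$ reaches a value below $\chi(0)$ for the first time at $t$. By Lemma \ref{lem:arc}(ii) in Appendix \ref{app:arc}, $A(t)\le C_0$. So $\ell(t)\le C_0$, and then $\psi(t)\ge-C_0$ because $\Theta\ge0$. The same lemma gives $\chi(t)\ge\psi(t)-2\pi$. Thus $\chi$ is bounded below, and Lemma \ref{lem:arc}(i) yields
\[ A(t)\le C_0+\tfrac12r^2\max_{[0,t]}\psi . \]
If $\psi$ is bounded above, then $\ell$ is bounded. Otherwise there are $t_k\to1$ with $\psi(t_k)=\max_{[0,t_k]}\psi$. At these points the terms $r^2\psi/2$ cancel in the last inequality of \eqref{eq:A}, so $\ell(t_k)$ is bounded.

In both cases we have trips with $t_k\to1$, with bounded $\ell$ and with a bounded number of passages. Pass to a subsequence along which the value of $a$ converges for each passage. If all the limits are positive, the trips converge to a trip ending in $\bar D^s$. Otherwise we cut them at the first passage with $a\to0$, and obtain a trip from $x(1)$ to $C^s$.
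\end{proof}

\subsection{Intersection of the stable and unstable manifolds}

\begin{lemma}\label{lem:spiral}
Let $G$ be the map of a homoclinic trip. Suppose that $G(C^u)$ has points outside $\bar D^s$ arbitrarily close to the end of the trip. Then for every large $k$ there is a transverse homoclinic trip which follows $G$, makes a passage with $\Theta=2\pi k+\mathrm{const}+o(1)$, and follows $\cR G^{-1}\cR$.
\end{lemma}
\begin{proof}
This is Conley's argument. The analytic curve $G(C^u)$ contains a half-arc $\varphi=\varphi_1(a)$, $a>0$, with $a\varphi_1'(a)\to0$ as $a\to0$. Its mirror image $\varphi=-\varphi_1(a)$ in $\Sigma^u$ lies on the stable manifold. By \eqref{eq:passage} we have to solve $2\varphi_1(a)+\Theta(a)=2\pi k$. Since $a\Theta'(a)$ has a nonzero limit, there is a simple root for each large $k$.
\end{proof}

Let $\cC\subset\cD$ be the set of parameters for which a continuous family of trips maps $C^u$ onto $C^s$. For these parameters the two branches coincide, and no homoclinic trip is transverse.

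\begin{theorem}\label{th:homoclinic}
For every $(\mu,h)\in\cD\setminus\cC$ there is a transverse homoclinic trip. The set $\cC$ is a closed analytic subset of $\cD$ with empty interior.
\end{theorem}
\begin{proof}
Suppose that there is no transverse homoclinic trip. Let $U$ be the set of points of $C^u$ which start a trip ending in $\bar D^s$. By Lemma \ref{lem:spiral}, $U$ is open and these trips depend continuously on the point. By Lemma \ref{lem:cont}, $U$ contains the end points of its components. So $U$ is empty or equals $C^u$.

We show that $U$ is not empty. If no point of $D^u$ reached $\bar D^s$, the orbits from $D^u$ would stay in $M\cup B^+$ and never return to $D^u$. They would sweep an infinite invariant volume, which is impossible. Since the maps $G$ are open, some point of $D^u$ has a trip ending in $D^s$. Move this point along a segment towards $C^u$. By Lemma \ref{lem:cont}, either we reach a point of $U$, or we meet a trip which ends on $C^s$. In the second case its mirror image starts at a point of $U$.

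Thus $U=C^u$. The image of $C^u$ is a Jordan curve in $\bar D^s$. By Stokes' theorem it encloses the area $\pi r^2$, so it is $C^s$. This proves the first claim. Transversality is an open condition, so $\cC$ is closed.

For parameters near a point of $\cC$, the map $G$ is defined on an annulus around $C^u$. The curves $G(C^u)$ and $C^s$ are close and enclose equal areas, so they meet. Such a parameter is in $\cC$ if and only if $a\circ G=0$ on $C^u$. Hence $\cC$ is analytic. Since $\cD$ is connected, it remains to exclude $\cC=\cD$.

By Theorem \ref{th:anchor} there is $\mu^*$ for which $z(\mu^*)$ is fixed by $\cR$, so that $L_1$ has a homoclinic loop. Replacing $\mu$ by $1-\mu$ if necessary, we may assume that the loop lies in our lobe. It is a trip from $w=0$ to $w=0$. Its map $G$ is analytic on a fixed disc for $(\mu,h)$ near $(\mu^*,h_*(\mu^*))$. For $\mu=\mu^*$ we have $G(0)=O(h-h_*)=O(r^2)$. So $G(0)\in D^s$ on an open subset of $\cD$. There the discs $G(D^u)$ and $D^s$ have a common point and equal areas, so their boundaries meet.

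Suppose that $\cC=\cD$. Then $G(C^u)=C^s$ on this open set. Put $h=h_*+N(0,|w|^2/2,\mu)$. The analytic function $|G(w)|^2-|w|^2$ of $(w,\mu)$ vanishes on an open set, and so identically. Taking $w=0$ we see that the loop persists, and varies continuously, for all $\mu$ near $\mu^*$. The loop is invariant under $\cR$ and crosses $\{Y=0\}$ only once near $z(\mu^*)$. Hence $P_X=0$ at $z(\mu)$ for $\mu$ near $\mu^*$. But $z(\mu)$ is analytic in $\mu$, so this contradicts the change of sign in Theorem \ref{th:anchor}.
\end{proof}

\subsection{Poles of the formal first integral}

Setting $\bar s=0$ in $H_\eps$ gives a Hamiltonian $H(z,s)$ with $s'=is$. Near $L_1$ we look for a formal first integral
\[ F=\sum_{j\ge0}s^jF_j,\qquad F_0=H_0 . \]
The equations are $(\cV+ij)F_j=f_j$, where $f_j$ is a linear combination of the Poisson brackets of $\Omega$ with $F_0,\dots,F_{j-1}$.

Expand $f_j$ in the monomials $\xi^kw^l$, with coefficients depending on $(a,I,\mu)$. Here a negative power of $\xi$ or $w$ stands for the positive power of $\eta$ or $\bar w$. The operator $\cV+ij$ multiplies such a term by $k\lambda+i(l\omega+j)$. On a small polydisc, independent of $j$, we have $|k\lambda+il\omega|\ge\mathrm{const}\,(|k|+|l|)$. So for each $j$ all but finitely many divisors are bounded away from zero.

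It follows that the $F_j$ are meromorphic on a fixed neighbourhood of $L_1$, which we may assume contains $B$. At real points $F_j$ is analytic unless $k\in\omega\mathbb Z$ for some $1\le k\le j$.

\begin{lemma}\label{lem:pole}
Let $\delta$ be small. Suppose that at $(\mu,h)\in\cD$ we have $2\pi/T=n/m$, where $m=5^{N}\ge25$ and $5\nmid n$. Then $F_1,\dots,F_{n-1}$ are analytic near $C^u$ and $C^s$. The function $F_n$, as a function of $(w,\mu,h)$, is unbounded near every point of $C^u$.
\end{lemma}
\begin{proof}
At $(0,0,\mu_1)$ we have $\omega_\mu\ne0$ if $\mu_1\ne1/2$. For $\mu_1=1/2$ we have $\omega_I<0$, by Lemma \ref{lem:twist} in Appendix \ref{app:twist}. So near each such point the level sets of $\omega(a,I,\mu)$ are connected analytic surfaces. Every value $\omega(0,I,\mu)$, with small $I>0$ and $\mu$ near $\mu_1$, is also taken at a nearby point $(0,0,\mu')$. By compactness, for small $\delta$ a connected surface $Z\subset\{\omega=n/m\}$ joins $(0,r^2/2,\mu)$ to some $(0,0,\mu')$.

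On $Z$ the only vanishing divisor with $j\le n$ is the one with $(k,l,j)=(0,-m,n)$. So near $Z$ the $F_j$ with $j<n$ are analytic, and
\[ F_n=\frac{R(a,I,\mu)\,\bar w^m}{n-m\omega}+\text{analytic}, \]
with $R$ analytic. It is enough to show that $R$ does not vanish identically on $Z$.

Suppose that it does. Then $F_n$ is analytic near $L_1$ for $\mu=\mu'$. We fix this mass ratio and work with formal series, treating $w$ and $\bar w$ as independent. We normalise $H$ to vanish at $L_1$, which is an equilibrium for all $s$. Canonical changes depending on $s$ and fixing $L_1$ remove all nonresonant terms, and give
\[ H=N+s^nR'(a,I)\bar w^m+O(s^{n+1}). \]
In the new variables $F_j=0$ for $0<j<n$, because $\cV+ij$ is injective. The equation for $F_n$ becomes $(\cV+in)F_n=\pm im\omega R'\bar w^m$. The left side does not contain the monomial $\bar w^m$, so $R'(0,0)=0$.

Thus $H$ vanishes modulo $s^{n+1}$ on the Lagrangian plane $\eta=w=0$, which is therefore invariant. By \eqref{eq:lin} its tangent space projects isomorphically to the positions. In the original variables it is the graph of a gradient $\nabla S(x,y,s)$, and $S$ solves the Hamilton--Jacobi equation modulo $s^{n+1}$. This contradicts Theorem \ref{th:5adic} in Appendix \ref{app:5adic}.
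\end{proof}

\subsection{The Melnikov functions}

Let $G$ be the Poincar\'e map of the PER3BP along a homoclinic trip, from $\{\xi=\rho\}$ to $\{\eta=\rho\}$. We define the Melnikov functions $\Phi_j$ by
\[ (F\circ G-F)\big|_{\bar s=0}=\sum_{j\ge1}s^j\Phi_j(w,\mu,h). \]
They are meromorphic on the domain of $G$, which we take to be connected. At a $j$-nonresonant parameter, $\Phi_1,\dots,\Phi_j$ are analytic near the homoclinic points. In the next two lemmas $G(C^u)$ refers to $s=0$.

\begin{lemma}\label{lem:nonzero}
Suppose that, for an open set of parameters, $G$ has a homoclinic point near which $G(C^u)\not\subset C^s$. Then some $\Phi_j$ is not identically zero.
\end{lemma}
\begin{proof}
The function $2\pi/T$ is analytic and nonconstant on $\cD$, and the fractions $n/5^N$ are dense. By Lemma \ref{lem:twist}, the derivative of $\omega$ with respect to $a$ along the energy level, at $a=0$, is nonzero on an open dense subset of $\cD$. So our open set contains a parameter at which this derivative is nonzero and Lemma \ref{lem:pole} applies.

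Take $x\in C^u$ near the homoclinic point, with $a(Gx)$ small and nonzero. Then $\omega(Gx)\ne n/m$, so $F_1,\dots,F_n$ are analytic near $Gx$. Hence $\Phi_n+F_n$ is analytic near $x$. Since $F_n$ is unbounded there, $\Phi_n\not\equiv0$.
\end{proof}

Let $j$ be the least index for which $\Phi_j$ is not identically zero as a function of $(w,\mu,h)$.

\begin{lemma}\label{lem:regular}
Let $(\mu,h)$ be $j$-nonresonant, with $\Phi_j(\cdot,\mu,h)\not\equiv0$. Suppose that
\begin{enumerate}
\item[(i)] $G$ has a transverse homoclinic point, or
\item[(ii)] $G$ is defined on an annulus around $C^u$, $G=\cR G^{-1}\cR$, and $G(C^u)$ meets $C^s$ but differs from it.
\end{enumerate}
Then $h$ is $j$-regular.
\end{lemma}
\begin{proof}
Consider a trip which follows $G$ several times, from points $x_1,\dots,x_l$ near homoclinic points, with passages in between. Passages preserve $F$. So the Melnikov functions of this trip vanish below order $j$, and the one of order $j$ is
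\begin{equation}\label{eq:sum}
\sum_{i=1}^le^{\sqrt{-1}\,jt_i}\,\Phi_j(x_i),
\end{equation}
where $t_i$ is the time from $x_1$ to $x_i$. By Lemma \ref{lem:F}, it suffices to find a transverse homoclinic trip at which \eqref{eq:sum} is nonzero.

We use the following observation. Let $\phi_1,\phi_2$ be analytic near $0$, let $0<a_k\to0$, and let $\tau_k=kT+\mathrm{const}+o(1)$. Then
\begin{equation}\label{eq:obs}
\phi_1(a_k)+e^{ij\tau_k}\phi_2(a_k)=0\ \text{ for all large }k\qquad\Longrightarrow\qquad\phi_1\equiv\phi_2\equiv0 .
\end{equation}
Indeed, otherwise $\phi_1(a_k)/\phi_2(a_k)$ would converge, while $e^{ijkT}$ does not. A passage with $\Theta=2\pi k+\mathrm{const}+o(1)$ has a duration of the form $\tau_k$, because its value of $a$ is exponentially small in $k$.

(i) Near the transverse point, $a$ and $b=a\circ G$ are coordinates. Let $\varphi^-(a,b)$ and $\varphi^+(a,b)$ be the angles of a point and of its image. A homoclinic trip as above is a sequence $a_0=0$, $a_1,\dots,a_{l-1}>0$, $a_l=0$ with
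\[ \Theta(a_i)=\varphi^-(a_i,a_{i+1})-\varphi^+(a_{i-1},a_i)+2\pi k_i,\qquad0<i<l . \]
For large $k_i$ the right side is a contraction in the unknowns $\Theta(a_i)$. So there is a unique solution. It is nondegenerate, which means that the trip is transverse.

Suppose that \eqref{eq:sum} vanishes for all these trips. The case $l=2$ and \eqref{eq:obs} give $\Phi_j(0,\cdot)\equiv\Phi_j(\cdot,0)\equiv0$. The case $l=3$ then gives $\Phi_j(a_1,a_2)=0$ for all large $k_1,k_2$. Write $\Phi_j=b^{e}\phi(a,b)$ with $\phi(\cdot,0)\not\equiv0$. Letting $k_2\to\infty$, we find that $\phi(\cdot,0)$ vanishes at the solutions $a_1(k_1)$ for $l=2$. These are positive and tend to $0$, which is a contradiction.

(ii) The curves $G(C^u)$ and $C^s$ enclose equal areas, so Lemma \ref{lem:spiral} applies at some homoclinic point. It gives transverse homoclinic trips which follow $G$ twice, one for each large $k$. Nearby trips are parameterised by the angles $(\varphi,\varphi')$ at the two ends of the passage. These range over a square independent of $k$, and $a=a_k$ solves $\Theta(a)=\varphi'-\varphi+2\pi k$. On this square \eqref{eq:sum} is the analytic function
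\[ \Phi_j\big(G^{-1}(a_k,\varphi)\big)+e^{ijt_2}\Phi_j(a_k,\varphi') . \]
If it vanished identically for all large $k$, then \eqref{eq:obs}, applied for each $(\varphi,\varphi')$, would give $\Phi_j(\cdot,\mu,h)\equiv0$. So for some $k$ it does not, and we apply (i) to that trip.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\cZ$ be the closure in $\cD$ of the set of parameters which are not $j$-regular for any $j$. By Theorem \ref{th:criterion}, the intervals which avoid $\cZ$ are drift intervals. Fix a point of $\cD$.

If the point is not in $\cC$, Theorem \ref{th:homoclinic} gives a transverse homoclinic trip. On a small rectangle of parameters its map $G$ is defined on a fixed disc and satisfies (i) of Lemma \ref{lem:regular}.

If the point is in $\cC$, then on a small rectangle $G$ is defined on a fixed annulus. At the given point the mirror image of the family of homoclinic trips is the same family, so $G=\cR G^{-1}\cR$ on the rectangle. Thus (ii) holds outside $\cC$.

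In both cases Lemma \ref{lem:nonzero} applies. Let $j$ be the least index with $\Phi_j\not\equiv0$. Multiply $\Phi_j$ by its divisors to obtain an analytic function $\tilde\Phi_j$, and choose $w_1$ with $\tilde\Phi_j(w_1,\cdot,\cdot)\not\equiv0$. Consider
\[ |\tilde\Phi_j(w_1,\mu,h)|^2\prod_{k=1}^{7j}\sin\big(kT(\mu,h)/2\big), \]
multiplied in the second case by a nonzero analytic function which vanishes on $\cC$. This function is analytic and not identically zero. By Lemma \ref{lem:regular}, its zero set contains the part of $\cZ$ in the rectangle.

After shrinking the rectangle, the function vanishes identically in $h$ for only finitely many $\mu$. For every other $\mu$ its zeros in $h$ are isolated. This gives (a), since $\mu_0$ is arbitrary. Covering $\cD$ by countably many rectangles gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:jupiter}]
The following facts are validated in \cite{CW} for every orbit of the interval. The orbit is hyperbolic and has a transverse homoclinic orbit. Its period lies in $[3.0417517493,3.0417517846]$, so its energy is $1$-nonresonant. Finally, there are a strip $S^+$ of angles and a constant $c_3>0$ with the following property. For each $y\in S^+$ there is $k$ such that $f^k\sigma(y)\in S^+$ for $\eps=0$, and the step $y\mapsto f^k\sigma(y)$ increases $H_0$ by at least $c_3\eps+O(\eps^2)$. This is the Melnikov inequality of \cite{CGMM}, which is checked in the proof of the main theorem of \cite{CW}.

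For $j=1$ we always have $\Delta\equiv_1s\Psi(h)$. If $\Psi(h_0)=0$, then each step which starts within $O(\eps)$ of the level $h_0$ changes $\cE$ by $O(\eps^2)$. Since $H_0=\cE+O(\eps)$, any $L$ steps change $H_0$ by at most $C\eps+O_L(\eps^2)$, with $C$ independent of $L$. This is impossible for $L>C/c_3$ and small $\eps$. So every energy of the interval is $1$-regular, and Theorem \ref{th:criterion} applies.
\end{proof}

\appendix

\section{The action of an embedded planar arc}\label{app:arc}

\begin{lemma}\label{lem:arc}
Let $g:[0,1]\to\{|w|\le r\}$ be a regular injective analytic arc. Let $\psi$ and $\chi$ be continuous arguments of $g'$ and of $g-g(0)$, with $\chi(0)=\psi(0)$.
\begin{enumerate}
\item[(i)] $\int_gI\,d\varphi\le\frac12r^2(\max\psi-\min\chi+4\pi)$.
\item[(ii)] If $\chi$ attains its minimum only at $1$, then $\int_gI\,d\varphi\le r^2/2$ and $|\psi(1)-\chi(1)|\le2\pi$.
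\end{enumerate}
\end{lemma}
\begin{proof}
For a regular injective arc $\zeta$, the argument of $\zeta(t')-\zeta(t)$ is continuous on the triangle $t\le t'$, and on the diagonal it is the argument of the tangent \cite{Hopf}. Suppose that each end point of the arc lies on a supporting line of the arc. Then this argument varies by at most $\pi$ along each of the other two sides of the triangle. So the tangent angles at the two ends differ by at most $2\pi$. We call this fact $(*)$.

(i) For $|w|\le r$ we have $\bar w=\frac1\pi\int_{|z|<r}(w-z)^{-1}\,d^2z$. Hence $\int_gI\,d\varphi$ is $r^2/2$ times the mean over $z$ of $\vartheta(1)-\vartheta(0)$, where $\vartheta=\arg(g-z)$.

Fix $z$ outside the arc. Let $t_0$ minimise $|g-z|$ and let $t_1$ maximise $\vartheta$. The arc $\log(g-z)$ has the tangent angle $\psi-\vartheta$. By $(*)$, applied to its part between $t_0$ and $t_1$,
\[ \vartheta(t_1)-\vartheta(t_0)\le\psi(t_1)-\psi(t_0)+2\pi . \]
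Now slide $z$ to $g(t_0)$ along a segment. For $t<t_0$ the segment does not meet $g([0,t])$. So the increment of $\arg(g-z)$ on $[0,t]$ changes by at most $2\pi$. Letting $t\to t_0$ we obtain
\[ \vartheta(t_0)-\vartheta(0)\le\psi(t_0)-\chi(t_0)+2\pi . \]
Adding the two inequalities and using $\vartheta(1)\le\vartheta(t_1)$ gives (i).

(ii) The arc $\zeta=\log(g-g(0))$ comes from $\operatorname{Re}\zeta=-\infty$ at the height $\chi(0)$ and ends at its lowest point. For small $t>0$ we can apply $(*)$ on $[t,1]$. Letting $t\to0$ gives $|\psi(1)-\chi(1)|\le2\pi$.

Continue the arc by the horizontal half-line to the left. The resulting simple curve runs clockwise around the region which it bounds. By Green's theorem, $\frac12\int e^{2\operatorname{Re}\zeta}\,d\operatorname{Im}\zeta\le0$. This integral differs from $\int_gI\,d\varphi$ by $\frac12\operatorname{Im}(\overline{g(0)}g(1))$, up to sign.
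\end{proof}

\section{The twist at equal masses}\label{app:twist}

\begin{lemma}\label{lem:twist}
At $(a,I,\mu)=(0,0,1/2)$ we have $\omega_I<0$, and the derivative of $\omega$ with respect to $a$ along the energy level is nonzero.
\end{lemma}
\begin{proof}
Here $c=8$. The Hamiltonian has no cubic terms, and its quartic term is $-32(x^4-3x^2y^2+\frac38y^4)$. So the quartic part of $N$ is the average of this term over the linear motion
\[
x=A\cos\varphi+B\cosh\tau,\qquad y=-kA\sin\varphi-lB\sinh\tau,
\]
where the average is the constant term in $e^{i\varphi}$ and $e^\tau$. By \eqref{eq:lin}, $k^2=(48\sqrt2+67)/7$ and $l^2=(48\sqrt2-67)/7$. The quadratic energy is
\[ \omega I-\lambda a=(28\sqrt2+32)A^2-(28\sqrt2-32)B^2 . \]
The average equals $-32(p_1A^4+p_2A^2B^2+p_3B^4)$, with
\[
p_1=\tfrac38-\tfrac38k^2+\tfrac9{64}k^4\in(45,46),\qquad
p_2=\tfrac32-\tfrac34(k^2-l^2)-\tfrac9{16}k^2l^2\in(-15,-14).
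\]
So the linear part of $\omega$ in $(a,I)$ is a negative multiple of $2p_1A^2+p_2B^2$. This gives $\omega_I<0$. Along the level $dB^2/dA^2>9$, and $2p_1+9p_2<0$.
\end{proof}

\section{The resonances $n/5^N$}\label{app:5adic}

Let $\mu$ be such that at $L_1$ we have $\omega=n/m$, where $m=5^N\ge25$ and $5\nmid n$. Then $2m<n<3m$. Put $\nu=1/\omega=m/n$ and $\beta=i\lambda\nu$.

With positions and momenta centred at $L_1$, and with $S=-i\omega W$, the Hamilton--Jacobi equation $isS_s+H(x,y,\nabla S,s)=0$ becomes
\begin{equation}\label{eq:HJ}
\tfrac12\big((W_x+i\nu y)^2+(W_y-i\nu x)^2\big)-\nu sW_s=\frac V{1+s},\qquad V=-\nu^2\big(\Omega-\Omega(L_1)\big).
\end{equation}
Write $W=\sum_{k\ge2}W_k=\sum W_{k,j}s^j$, where $k$ is the degree in $(x,y)$. Let $A(s)$ be the matrix of the linear field $\nabla W_2+i\nu(y,-x)$. The plane $\eta=w=0$ corresponds to the following condition. The matrix $A(0)$ has the eigenvalues $1$ and $\beta$, and its eigenvectors are those of the solutions $e^{-i\omega\theta}$ and $e^{\lambda\theta}$ of \eqref{eq:lin}.

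\begin{theorem}\label{th:5adic}
No formal series $W$ with this $A(0)$ solves \eqref{eq:HJ} modulo $s^{n+1}$.
\end{theorem}
\begin{proof}
Suppose that one does. All series are taken modulo $s^{n+1}$, and only degrees $k\le m$ are used.

\emph{Step 1: an absolute value.} By \eqref{eq:char}, $\hat c=\nu^2c$ satisfies
\[ 2\hat c^2-(1+\nu^2)\hat c-(1-\nu^2)^2=0 . \]
This polynomial is irreducible over $\mathbb Q$. Indeed, $9n^4$ times its discriminant is $b^2+32m^4$, where $b=9n^2-7m^2$ is positive and prime to $5$. Suppose that this is the square of an integer $b'>0$. Then $m^4$ divides one of the numbers $b'\pm b$, so $m^4<2b'<164m^2$, which is false.

By Hensel's lemma the polynomial has a root $-\frac12+O(\nu^2)$ in $\mathbb Q_5$. So the $5$-adic absolute value has an extension $|\cdot|$ to $\mathbb C$ for which $\hat c$ is this root. We call a series integral if its coefficients satisfy $|\cdot|\le1$. We write $\equiv$ if the coefficients of the difference satisfy $|\cdot|<1$, and $O(\nu^k)$ for $\nu^k$ times an integral series.

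Since $|c|>1$ and $c=(4-2d)/(1-2d-d^2)$, the number $d$ is integral and $\varkappa:=d+1$ satisfies $\varkappa^2\equiv2$. So $d_1$, $d_2$ and $4-2d$ are units, and so is $(d_2-d_1)^2=1-4d\equiv\varkappa$. By \eqref{eq:masses} and the Legendre expansion, $V$ is integral. It is even in $y$.

By \eqref{eq:char}, $\beta^2\equiv-\frac12\equiv2$, and so $V_2\equiv(x^2+\beta^2y^2)/2$. By \eqref{eq:lin} the eigenvectors of $A(0)$ are
\[
\Big(1,\ \frac{2i\nu}{\hat c-\nu^2-1}\Big)\equiv(1,0),\qquad
\Big(\frac{2\nu^2\lambda}{\nu^2\lambda^2-\nu^2-2\hat c},\ 1\Big)\equiv(0,1).
\]
Hence $A(0)\equiv\operatorname{diag}(1,\beta)$. Since $2$ is not a square modulo $5$, we have $|k_1+\beta k_2|=\max(|k_1|,|k_2|)$ for all integers $k_1,k_2$.

\emph{Step 2: degrees below $m$.} For a homogeneous polynomial $P$, let $|P|$ be the largest absolute value of its coefficients, and let $\|P\|=|\nabla P|$. Let $\cL_s$ be the derivative along the field $A(s)$, and let $\cL=x\partial_x+\beta y\partial_y$. Then $|\cL P|=\|P\|$. If $P\neq0$ has degree $2\le k<m$, then $|\nu P|<|kP|\le\|P\|$. Hence
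\begin{equation}\label{eq:iso}
|(\cL_0-\nu j-\cL)P|<\|P\|,\qquad|(\cL_0-\nu j)P|=\|P\|\qquad(j\in\mathbb Z).
\end{equation}

Define $U_2=(x^2+\beta y^2)/2$, and for $3\le k\le m$ define $U_k$ by
\[ \cL U_k=V_k-\tfrac12\sum_{l=3}^{k-1}\nabla U_l\cdot\nabla U_{k+2-l}. \]
Then $U=\sum U_k$ is even in $y$, its gradient is integral, and $\frac12\nabla U\cdot\nabla U\equiv V$. Put $\varsigma=(1+s)^{1/2}$, which is integral. We claim that
\begin{equation}\label{eq:frozen}
\nabla W_k\equiv\varsigma^{-1}\nabla U_k\qquad\text{for }k<m .
\end{equation}
This is true for the coefficient $(k,j)=(2,0)$. For any other $(k,j)$, equation \eqref{eq:HJ} expresses $(\cL_0-\nu j)W_{k,j}$ through $V_k$ and products of gradients of lexicographically earlier coefficients. By \eqref{eq:iso}, the coefficients of $\varsigma^{-1}U$ satisfy the same relations up to $\equiv$. So \eqref{eq:frozen} follows by induction from the second part of \eqref{eq:iso}.

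In degree $m$ equation \eqref{eq:HJ} reads
\begin{equation}\label{eq:degm}
(\cL_s-\nu s\partial_s)W_m=K:=\frac{V_m}{1+s}-\tfrac12\sum_{l=3}^{m-1}\nabla W_l\cdot\nabla W_{m+2-l}.
\end{equation}
By \eqref{eq:frozen}, $K\equiv\varsigma^{-2}\cL U_m$. So
\begin{equation}\label{eq:K}
K(1,0,s)\equiv\varsigma^{-2}\,\omega_N,\qquad\omega_N:=[x^{m-1}]\,U_x(x,0).
\end{equation}

\emph{Step 3: $\omega_N$ is a unit.} From \eqref{eq:masses} we find
\[
V(x,0)=-\frac{\nu^2x^2}2-\hat c\,x^2\frac LQ,\qquad
L=1+\frac{(d_2-d_1)(1-d)}{d(4-2d)}x,\qquad Q=\Big(1+\frac x{d_1}\Big)\Big(1-\frac x{d_2}\Big).
\]
Hence $U_x(x,0)\equiv x(L/Q)^{1/2}=xL\,p^{-1/2}$ up to degree $m-1$, where $p=LQ$. In the variable $t=(d_2-d_1)x$ we have
\begin{gather*}
L\equiv1+(2\varkappa+3)t,\qquad Q\equiv1+(\varkappa+1)t+(2\varkappa+4)t^2,\\
p\equiv1+(3\varkappa+4)t+(2\varkappa+1)t^2+4\varkappa t^3 .
\end{gather*}
It follows that
\[ [t^4]\,p^2\equiv[t^4]\,tLp^2\equiv\varkappa+2\not\equiv0 . \]
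We now iterate as for the Hasse invariant. Write $p^{-1/2}=p^2(p^{-1/2})^5$, and put $e_N=[t^{5^N-1}]\,p^{-1/2}$. The polynomials $p^2$ and $tLp^2$ have degree less than $9$. Therefore
\[ e_N\equiv(\varkappa+2)e_{N-1}^5,\qquad[t^{5^N-1}]\,tLp^{-1/2}\equiv(\varkappa+2)e_{N-1}^5 . \]
Since $e_0=1$, all these numbers are units, and so is $\omega_N$.

\emph{Step 4: the obstruction.} Write $A_{12}=a_{12}+i\nu$ and $A_{21}=a_{12}-i\nu$. The coefficients of $xy$ and $x^2$ in \eqref{eq:HJ} give
\begin{gather*}
a_{12}(A_{11}+A_{22})=\nu sa_{12}'-i\nu(A_{11}-A_{22}),\\
A_{11}^2+A_{21}^2-\nu sA_{11}'=-(2\hat c+\nu^2)\varsigma^{-2}.
\end{gather*}
We know that $A\equiv\varsigma^{-1}\operatorname{diag}(1,\beta)$ and $2\hat c=-1+O(\nu^2)$. So $A_{12}$ and $A_{21}$ are $O(\nu)$, and
\[ A_{11}=\varsigma^{-1}-\frac{\nu s\varsigma'}{2\varsigma}+O(\nu^2). \]

The surface $y=k(s)x$ is invariant under the field $\cL_s-\nu s\partial_s$ if
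\[ (A_{22}-A_{11})k=A_{12}k^2-A_{21}-\nu sk' . \]
By contraction this has a solution $k=O(\nu)$. On the surface the field multiplies $x$ by
\[ b(s)=A_{11}+A_{12}k=\varsigma^{-1}-\frac{\nu s\varsigma'}{2\varsigma}+O(\nu^2). \]
The number $b(0)\equiv1$ is an eigenvalue of $A(0)$, so $b(0)=1$.

Put $v(s)=W_m(1,k(s),s)$. Restricting \eqref{eq:degm} to the surface gives $nbv-sv'=\nu^{-1}K(1,k,s)$. With
\[ E=\exp\Big(-n\int_0^s(b-1)\frac{ds}s\Big) \]
this becomes $n(Ev)-s(Ev)'=\nu^{-1}EK(1,k,s)$. The left side has no term $s^n$, so
\begin{equation}\label{eq:zero}
[s^n]\,E\,K(1,k,s)=0 .
\end{equation}

Substitute
\[ s=\frac{4\tau}{(1-\tau)^2},\qquad\varsigma=\frac{1+\tau}{1-\tau},\qquad\frac{ds}s=\varsigma\frac{d\tau}\tau . \]
The first two terms of $b$ contribute to $E$ the integral factor
\[ \Big(\frac s{4\tau}\Big)^n\varsigma^{m/2}=\Big(\frac{1+\varsigma}2\Big)^{2n}\varsigma^{m/2}. \]
The integration divides coefficients by integers $j\le n<5m$, for which $|j|\ge|\nu|$. So the term $O(\nu^2)$ contributes $\exp(O(\nu))\equiv1$. By \eqref{eq:K} and the invariance of residues,
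\[
[s^n]\,E\,K(1,k,s)\equiv\omega_N\,4^{-n}\operatorname{Res}\Big(\tau^{-n}\varsigma^{m/2-2}\frac{ds}s\Big)=\omega_N\,4^{-n}\,[\tau^n]\,\varsigma^{m/2-1}.
\]
Since $\varsigma^{1/2}=1+\tau+\frac12\tau^2+\cdots$ and $m$ is a power of $5$,
\[
\varsigma^{m/2}\equiv1+\tau^m+\tfrac12\tau^{2m}+\cdots,\qquad\varsigma^{-1}=1+2\sum_{l\ge1}(-\tau)^l .
\]
As $m$ is odd and $2m<n<3m$, we obtain
\[ [\tau^n]\,\varsigma^{m/2-1}\equiv2(-1)^n\big(1-1+\tfrac12\big)=(-1)^n . \]
So the left side of \eqref{eq:zero} is a unit, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AFKP} P. Albers, U. Frauenfelder, O. van Koert, G. P. Paternain, Contact geometry of the restricted three-body problem, Comm. Pure Appl. Math. 65 (2012); arXiv:1010.2140.

\bibitem{Arn} V. I. Arnold, Instability of dynamical systems with many degrees of freedom, Dokl. Akad. Nauk SSSR 156 (1964) 9--12.

\bibitem{CG} M. J. Capi\'nski, M. Gidea, Arnold diffusion, quantitative estimates, and stochastic behavior in the three-body problem, Comm. Pure Appl. Math. 76 (2023).

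\bibitem{CG2} M. J. Capi\'nski, M. Gidea, Arnold diffusion in the full three-body problem, arXiv:2504.09273.

\bibitem{CGL} M. J. Capi\'nski, M. Gidea, R. de la Llave, Arnold diffusion in the planar elliptic restricted three-body problem: mechanism and numerical verification, Nonlinearity 30 (2017) 329--360.

\bibitem{CGMM} M. J. Capi\'nski, J. Gonzalez, J.-P. Marco, J. D. Mireles James, Computer assisted proof of drift orbits along normally hyperbolic manifolds, Commun. Nonlinear Sci. Numer. Simul. 106 (2022) 105970.

\bibitem{CWZ} M. J. Capi\'nski, A. Wasieczko-Zaj\k ac, Geometric proof of strong stable/unstable manifolds with application to the restricted three body problem, Topol. Methods Nonlinear Anal. 46 (2015) 363--399.

\bibitem{CW} M. J. Capi\'nski, N. Wodka, Computer assisted proof of drift orbits along normally hyperbolic manifolds II: application to the restricted three body problem, arXiv:2105.07204.

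\bibitem{CZ} M. J. Capi\'nski, P. Zgliczy\'nski, Transition tori in the planar restricted elliptic three-body problem, Nonlinearity 24 (2011) 1395--1432.

\bibitem{Con} C. C. Conley, Low energy transit orbits in the restricted three-body problem, SIAM J. Appl. Math. 16 (1968); On the ultimate behavior of orbits with respect to an unstable critical point I, J. Differential Equations 5 (1969).

\bibitem{DKRS} A. Delshams, V. Kaloshin, A. de la Rosa, T. M. Seara, Global instability in the restricted planar elliptic three body problem, Comm. Math. Phys. 366 (2019) 1173--1228.

\bibitem{DLS} A. Delshams, R. de la Llave, T. M. Seara, Geometric properties of the scattering map of a normally hyperbolic invariant manifold, Adv. Math. 217 (2008) 1096--1153.

\bibitem{GT} V. Gelfreich, D. Turaev, Arnold diffusion in a priori chaotic symplectic maps, Comm. Math. Phys. 353 (2017).

\bibitem{GLS} M. Gidea, R. de la Llave, T. M. Seara, A general mechanism of diffusion in Hamiltonian systems: qualitative results, Comm. Pure Appl. Math. 73 (2020) 150--209.

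\bibitem{Gio} A. Giorgilli, Unstable equilibria of Hamiltonian systems, Discrete Contin. Dyn. Syst. 7 (2001) 855--871.

\bibitem{GKMR} M. Guardia, V. Kaloshin, P. Mart\'in, P. Rold\'an, Stochastic behavior along mean motion resonances in the restricted planar 3-body problem, arXiv:2603.19894.

\bibitem{GPS} M. Guardia, J. Paradela, T. M. Seara, A degenerate Arnold diffusion mechanism in the restricted 3-body problem, arXiv:2302.06973.

\bibitem{HPS} M. W. Hirsch, C. C. Pugh, M. Shub, Invariant Manifolds, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{Hopf} H. Hopf, \"Uber die Drehung der Tangenten und Sehnen ebener Kurven, Compositio Math. 2 (1935).

\bibitem{LS1} L. Liu, P. A. S. Salom\~ao, Finite energy foliations and global dynamics in the restricted three-body problem, arXiv:2506.17867.

\bibitem{LS2} L. Liu, P. A. S. Salom\~ao, The dynamics through the first two Lagrange necks in the small-mass restricted three-body problem, arXiv:2611.09034.

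\bibitem{LMS} J. Llibre, R. Mart\'inez, C. Sim\'o, Transversality of the invariant manifolds associated to the Lyapunov family of periodic orbits near $L_2$ in the restricted three-body problem, J. Differential Equations 58 (1985).

\bibitem{McG} R. McGehee, Some homoclinic orbits for the restricted three-body problem, Ph.D. thesis, University of Wisconsin, 1969.

\bibitem{Mos} J. Moser, On the generalization of a theorem of A. Liapounoff, Comm. Pure Appl. Math. 11 (1958).

\bibitem{Poi} H. Poincar\'e, Les m\'ethodes nouvelles de la m\'ecanique c\'eleste, Vol. I, Chapter V, Gauthier-Villars, 1892.

\bibitem{Xia} Z. Xia, Melnikov method and transversal homoclinic points in the restricted three-body problem, J. Differential Equations 96 (1992).

\end{thebibliography}

\end{document}
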